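\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[paper=a4paper,margin=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bfa}{\mathbf{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\ds}{\widetilde{d\sigma}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator*{\avg}{avg}
\numberwithin{equation}{section}

\begin{document}
\title{The critical exponent for discrete spherical averages over sparse sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $n\geq5$ and any sequence of squared radii whose counting function is subpolynomial, we find the critical exponent for $\ell^p(\Z^n)$-boundedness of the discrete spherical maximal operator. It follows that the operator is bounded for every lacunary sequence exactly when $p>(n-1)/(n-2)$, which disproves the conjectured range $p>n/(n-1)$. We also characterize the sets of radii, sparse or not, for which it is bounded for all $p>1$.
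\end{abstract}

\maketitle

\section{Introduction}

Fix $n\geq5$ and let $r(\la)$ count the $x\in\Z^n$ with $|x|^2=\la$. For an infinite set $\La\subset\N$ we study
\[
A_\la f(y)=\frac1{r(\la)}\sum_{|x|^2=\la}f(y-x),\qquad A_*f=\sup_{\la\in\La}|A_\la f|.
\]
Magyar, Stein, and Wainger \cite{MSW} proved that for $\La=\N$ the operator $A_*$ is bounded on $\ell^p(\Z^n)$ precisely when $p>n/(n-2)$.

Over $\R^n$ the effect of restricting the radii is well understood. Lacunary radii give every $p>1$ \cite{Calderon}, and Seeger, Wainger, and Wright \cite{SWW} found the critical exponent of an arbitrary set of radii. To state their result for the radii $\la^{1/2}$, $\la\in\La$, let $N_\infty(t)$ be the supremum over $R>0$ of the largest number of these radii that lie in $[R,2R]$ and are $R/t$-separated. Put
\[
\kappa(\La)=\limsup_{t\to\infty}\frac{\log N_\infty(t)}{\log t}\leq1.
\]
The Euclidean maximal operator is then bounded on $L^p(\R^n)$ for $p>1+\kappa(\La)/(n-1)$, and unbounded below this exponent.

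The discrete question was raised by Hughes \cite{Hughes1}. Cook \cite{Cook} showed that $\la_l=(2^l)!$ gives every $p>1$, and Kesler, Lacey, and Mena \cite{KLM} extended this to $\la_l=m_l!$ with $\log m_l/\log l\to\infty$. Lee, Li, Liang, and Shen \cite{LLLS} have since found sharp endpoint estimates for such sequences, and the critical exponents of certain unions of factorial blocks. For a general lacunary sequence the best known range is $p>(n-2)/(n-3)$ \cite{KLM,CH}, while a construction of Zienkiewicz, developed in \cite{CH}, rules out $p<n/(n-1)$. Cook and Hughes \cite{CH} conjectured that $p>n/(n-1)$ is the truth. Hughes \cite{Hughes2} recently proposed a formula for the critical exponent of any $\La$, built from its dimensions at the individual primes, which makes the same prediction.

It turns out that the primes cannot be treated one at a time. Let $N(q)$ be the number of residue classes modulo $q$ that meet $\La$, let $\omega(q)$ be the number of distinct prime factors of $q$, and define
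\begin{equation}\label{beta}
\beta(\La)=\limsup_{q\to\infty}\frac{\log N(q)}{\log\big(q^{n-1}/\omega(q)!\big)},\qquad
p(\La)=1+\max\Big\{\beta(\La),\frac{\kappa(\La)}{n-1}\Big\}.
\end{equation}
Call $\La$ \emph{sparse} if $|\La\cap[1,Q]|=Q^{o(1)}$ as $Q\to\infty$. Our main result is the following.

\begin{thm}\label{thm1}
If $n\geq5$ and $\La$ is sparse, then $A_*$ is bounded on $\ell^p(\Z^n)$ for $p>p(\La)$ and unbounded for $1\leq p<p(\La)$.
\end{thm}

Since $N(q)\leq q$ and $\omega(q)!\leq q$, we always have $p(\La)\leq(n-1)/(n-2)$. Lacunary sequences are sparse and have $\kappa=0$, and for them the problem has a complete answer.

\begin{thm}\label{thm2}
Let $n\geq5$. The operator $A_*$ is bounded on $\ell^p(\Z^n)$ for every lacunary $\La$ if and only if $p>(n-1)/(n-2)$. For $\la_l=l!+l$ it is unbounded whenever $p\leq(n-1)/(n-2)$.
\end{thm}

Both of the conjectures above therefore fail in every dimension $n\geq5$. The next statement, which has no sparsity hypothesis, identifies all sets that behave like Cook's example.

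\begin{thm}\label{thm3}
Let $n\geq5$ and let $\La\subset\N$ be any infinite set. Then $A_*$ is bounded on $\ell^p(\Z^n)$ for all $p>1$ if and only if $N(q)=q^{o(1)}$ and $\kappa(\La)=0$.
\end{thm}

For $\la_l=m_l!$ one has $N(q)\leq1+\#\{l:m_l<q\}$, so this contains the results on factorial sequences in \cite{Cook,KLM}. The term $\omega(q)!$ in \eqref{beta} reflects the fact that a single radius can be well placed modulo many primes at once, and the gains from these primes add up.

\section{Outline}

Throughout, $\p$ is a prime, $M\geq2$ is an integer, $\tau$ and $\mu$ are the divisor and M\"obius functions, $e(z)=e^{2\pi iz}$, and $U_q=(\Z/q\Z)^*$. Implied constants may depend on $n$, $p$, $\La$ and a small $\eps>0$. When $\eps$ is arbitrary we are content to prove a bound $M^\eps$ in the form $M^{O(\eps)}$.

The arithmetic takes place on the group $G=\widehat\Z^n=\prod_\p G_\p$ with its Haar probability measure, where $G_\p$ is the $n$th power of the $\p$-adic integers. (See \cite{Tao} for this point of view on major arcs.) Periodic functions on $\Z^n$ are regarded as functions on $G$. Let $\E_q$ be conditional expectation given $x\bmod q$. Then $\Delta_q=\sum_{d|q}\mu(q/d)\E_d$ projects onto the frequencies with denominator exactly $q$. Both operators also act on measures.

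Let $c_q(m)=\sum_{a\in U_q}e(am/q)$, and let $T_{q,\la}$ be convolution on $G$ with $c_q(|x|^2-\la)$. It annihilates frequencies whose denominator does not divide $q$, and its multiplier at $\bfa/q$ is
\begin{equation}\label{mult}
\sum_{a\in U_q}e(-\la a/q)F_q(a,\bfa),\qquad F_q(a,\bfa)=q^{-n}\sum_{s\bmod q}e\big((a|s|^2+s\cdot\bfa)/q\big).
\end{equation}
The Gauss sum bound $|F_q(a,\bfa)|\lesssim q^{-n/2}$ and the identity $\sum_{d|q}c_d(m)=q\one_{q|m}$ give
\begin{gather}
\big\|\sup_{\la\in\N}|T_{q,\la}g|\big\|_{L^2}\lesssim q^{1-n/2}\|g\|_{L^2},\label{gauss}\\
|\{x\in G:|x|^2\equiv\la \bmod q\}|\lesssim 1/q.\label{count}
\end{gather}
They also show that $\nu_\la=\sum_{q\geq1}c_q(|x|^2-\la)\,dx$ is a positive measure. It is the product of the measures $\nu_{\la,\p}=\lim_i\p^i\one_{\p^i\mid |x|^2-\la}\,dx$ on $G_\p$, which have mass $1+O(\p^{-3/2})$. Its total mass is the singular series, which is classically $\asymp1$ for $n\geq5$. For a set $\cP$ of primes, $\nu_\la^\cP*f$ denotes convolution with $\prod_{\p\in\cP}\nu_{\la,\p}$ in the variables $x_\cP=(x_\p)_{\p\in\cP}$ only.

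Let $\zeta$ be an even smooth function supported in $(-1/4,1/4)^n$ and equal to one on $[-1/8,1/8]^n$. Let $\ds$ be the Fourier transform of the normalized measure on the unit sphere of $\R^n$, and let $k_\la$ be the function on $\R^n$ with Fourier transform $\zeta(\la^{1/2}\xi/M)\ds(\la^{1/2}\xi)$. We approximate
\[
\bar A_\la=\pi^{-n/2}\Gamma(n/2)\la^{1-n/2}r(\la)A_\la,
\]
which is comparable to $A_\la$, by convolution on $\Z^n$ with
\[
\Omega_{\la,M}(x)=k_\la(x)\sum_{q\leq M}\Delta_q\nu_\la(x).
\]
This is a variant of the main term in \cite{KLM}. As there, we work with indicator functions and balance two estimates.

\begin{lemma}\label{lp}
Let $\La$ be sparse, $p(\La)<p<3/2$ and $\eps>0$. There is $C_0\geq10$ such that for all $M$, all finite $F\subset\Z^n$ and all $\alpha>0$,
\[
\Big|\Big\{\sup_{\la\in\La,\ \la\geq M^{C_0}}|\Omega_{\la,M}*\one_F|>\alpha\Big\}\Big|\lesssim M^\eps\alpha^{-p}|F|.
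\]
\end{lemma}

\begin{lemma}\label{l2}
We have $\big\|\sup_{\la\geq M^{10}}|\bar A_\la f-\Omega_{\la,M}*f|\big\|_{\ell^2}\lesssim M^{-1/3}\|f\|_{\ell^2}$.
\end{lemma}

These imply the positive part of Theorem \ref{thm1}. Indeed, only $O(M^\eps)$ elements of $\La$ are smaller than $M^{C_0}$, and each $A_\la$ is a contraction on $\ell^1$. Hence for $0<\alpha<1$,
\[
|\{A_*\one_F>\alpha\}|\lesssim\big(M^\eps\alpha^{-1}+M^{-2/3}\alpha^{-2}+M^\eps\alpha^{-p}\big)|F|.
\]
The choice $M=\lceil\alpha^{-3/2}\rceil$ gives restricted weak type $(p+2\eps,p+2\eps)$. Interpolation with $\ell^\infty$ then gives every exponent above $p(\La)$.

Lemma \ref{lp} is the heart of the matter. Section 3 bounds the maximal operator on $G$, where distinct primes are independent, and Section 4 carries the bound over to cubes in $\Z^n$, where they are not. Lemma \ref{l2} is proved in Section 5. Section 6 contains the lower bounds and completes the proofs of the three theorems.

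\section{$L^p(G)$-estimates}

In this section $1+\beta(\La)<p<3/2$. Our aim is the following.

\begin{lemma}\label{prof}
Uniformly over finite sets $\cP$ of primes,
$\big\|\sup_{\la\in\La}|\nu_\la^\cP*f|\big\|_{L^p}\lesssim\|f\|_{L^p}$.
\end{lemma}

We start with a single prime. When $\la$ is highly divisible by $\p$ the sphere degenerates to a cone, and interpolating between $L^1$ and $L^2$ is wasteful. We use instead a decomposition by density, an idea taken from \cite{HNS}.

\begin{lemma}\label{local}
Let $q=\p^i$ with $i\geq1$, and let $g\geq0$ on $G_\p$. There are functions $X_{j,\la}\geq0$ on $G_\p$, for $0\leq j\leq i$, such that $X_{j,\la}$ depends on $\la$ only modulo $\p^j$ and
\[
|T_{q,\la}g|\leq\sum_{j=0}^iX_{j,\la},\qquad
\|X_{j,\la}\|_p^p\lesssim q^\eps\,\p^{-j(n-1)(p-1)-(i-j)/2}\|g\|_p^p.
\]
\end{lemma}

\begin{proof}
We may assume that $g$ is $q$-periodic and $\|g\|_p=1$, so that $g\leq q^n$. The kernel of $T_{q,\la}$ has $L^1$ norm $O(1)$ by \eqref{count}. Thus the values of $g$ below $q^{-n}$ contribute $O(q^{-n})$, which can be put into $X_{i,\la}$. The other values lie in $O(\log q)$ dyadic ranges. It is therefore enough to treat $0\leq g\leq\one_F$, with $F$ a $q$-periodic set and $|F|$ in place of $\|g\|_p^p$.

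Completing the square turns \eqref{mult} into $q^{-n/2}$ times a Kloosterman or Sali\'e sum (a bounded combination of these if $\p=2$). The Weil--Sali\'e bounds \cite[Chapters 11 and 12]{IK} show that it is $O\big(q^{(1-n)/2+\eps}(|\bfa|^2,q)^{1/2}\big)$. Since $(m,q)\leq\sum_{d|q}\tau(q/d)c_d(m)$, we get
\[
\|T_{q,\la}h\|_2^2\lesssim q^{1-n+\eps}\max_{d|q}J_d(h),\qquad
J_d(h)=\Big|\sum_{\bfa\bmod q}c_d(|\bfa|^2)|\widehat h(\bfa/q)|^2\Big|.
\]
By the Gauss sum bound, the kernel of the multiplier $c_d(|\bfa|^2)$ is $O(d^{1+n/2})$ times that of $\E_{q/d}$. So for $h\geq0$,
\begin{equation}\label{Jd}
J_d(h)\lesssim\min\Big\{d\int h^2,\ d^{1+n/2}\int h\,\E_{q/d}h\Big\}.
\end{equation}

For $y\in F$ put
\[
\gamma(y)=\max_{d|q}\min\{d,\ d^{1+n/2}\E_{q/d}\one_F(y)\}\in[1,q].
\]
Split $F$ into $O(\log^2q)$ parts, on each of which one fixed $d$ attains the maximum and $\gamma\leq\gamma(y)<2\gamma$ for one fixed power of two $\gamma\leq d$. Let $F'$ be such a part and $h=g\one_{F'}$. For each $d'|q$, use the first bound in \eqref{Jd} if $d'<2\gamma$ and the second otherwise. This gives
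\begin{equation}\label{hL2}
\|T_{q,\la}h\|_2^2\lesssim q^{1-n+\eps}\gamma|F|.
\end{equation}
If $d=1$ then $\gamma=1$. H\"older's inequality between \eqref{hL2} and $\|T_{q,\la}h\|_1\lesssim|F|$ then shows that $|T_{q,\la}h|$ can be put into $X_{i,\la}$.

Suppose $d>1$ and write $q/d=\p^j$. As $c_q(m)=0$ unless $\p^{i-1}|m$, the function $T_{q,\la}h$ is supported on
\[
Y_\la=\{x:|x-y|^2\equiv\la\bmod \p^j\text{ for some }y\in F'\}.
\]
The set $F$ has density at least $\gamma d^{-1-n/2}$ in each class modulo $q/d$ that meets $F'$. Counting these classes and using \eqref{count}, we find $|Y_\la|\lesssim q^{n-1}d^{2-n/2}\gamma^{-1}|F|$. Let $u=q^{1-n}\gamma^{1/(2-p)}$. By \eqref{hL2},
\[
\int_{|T_{q,\la}h|>u}|T_{q,\la}h|^p\leq u^{p-2}\|T_{q,\la}h\|_2^2\lesssim q^{-(n-1)(p-1)+\eps}|F|,
\]
so this part of $|T_{q,\la}h|$ goes into $X_{i,\la}$. The rest is at most $u\one_{Y_\la}$, which goes into $X_{j,\la}$ because
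\[
u^p|Y_\la|\lesssim q^{-(n-1)(p-1)}\gamma^{2(p-1)/(2-p)}d^{2-n/2}|F|\leq(q/d)^{-(n-1)(p-1)}d^{-1/2}|F|.
\]
The last step uses $\gamma\leq d$ and $2/(2-p)\leq4\leq n-1$.
\end{proof}

Next we add up the contributions of primes of similar size. For a set $\cS$ of primes and a function $f$ of $x_\cS$, let $f_\p$ be the conditional expectation of $f$ given $x_\p$, and set
\[
L_\la^\cS f=\sum_{\p\in\cS}\sum_{i\geq1}T_{\p^i,\la}f_\p.
\]

\begin{lemma}\label{first}
There are $\eta,\delta>0$ such that if $P\geq2$ and $\cS\subset[P,P^{1+\eta})$, then
\[
\big\|\sup_{\la\in\La}|L^\cS_\la f|\big\|_p\lesssim P^{-\delta}\|f\|_p.
\]
\end{lemma}

\begin{proof}
Take $f\geq0$ with $\|f\|_p=1$, and let $p'$ be the dual exponent. Rosenthal's inequality \cite{Rosenthal} says that independent variables $u_\p\geq0$ satisfy
\[
\Big\|\sum u_\p\Big\|_{p'}\leq K_0\Big(\sum\|u_\p\|_{p'}^{p'}\Big)^{1/p'}+K_0\sum\|u_\p\|_1,
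\]
with $K_0$ depending only on $p$. Put $g_\p=f_\p\one_{f_\p>2K_0}$, $u_\p=g_\p^{p-1}$ and $I=\sum\|g_\p\|_p^p$. Then $I=\int f\sum u_\p\leq K_0I^{1/p'}+I/2$, so $I\lesssim1$. The bounded functions $f_\p-g_\p$ contribute $O(\sum_{\p\geq P}\p^{1-n/2})=O(P^{-1/2})$ by \eqref{gauss}.

Apply Lemma \ref{local} to each $g_\p$. Fix $i$ and $j$, and call the resulting functions $X_\p(\la)$. They are independent for distinct $\p$, and
\[
\Sigma:=\sum_{\p\in\cS}\max_\la\|X_\p(\la)\|_p^p\lesssim P^{\eta i-j(n-1)(p-1)-(i-j)/2}.
\]
Choose $\beta(\La)<b<p-1$, so that $N(q)\lesssim(q^{n-1}/\omega(q)!)^b$ for all $q$. For distinct $\p_1,\dots,\p_k\in\cS$ we have $k\leq P^{1+\eta}$ and $k!\geq(k/3)^k$, whence
\[
N\big((\p_1\cdots\p_k)^j\big)\leq(\Theta k^{1-p})^k,\qquad
\Theta=\begin{cases}CP^{(1+\eta)(j(n-1)b+p-1-b)},&j\geq1,\\ P^{(1+\eta)(p-1)},&j=0.\end{cases}
\]
Let $Y_k$ be the supremum over $\la\in\La$ of the $k$th largest of the numbers $X_\p(\la)$. Then $Y_k^{pk}$ is at most the sum of $\prod_{s=1}^kX_{\p_s}(\la)^p$ over all $k$-subsets $\{\p_1,\dots,\p_k\}$ of $\cS$ and all residues $\la$ of $\La$ modulo $(\p_1\cdots\p_k)^j$. By independence,
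\[
\int Y_k^{pk}\leq(\Theta k^{1-p})^k\,\frac{\Sigma^k}{k!}\leq(3\Theta\Sigma k^{-p})^k.
\]
Thus $\|Y_k\|_p\lesssim(\Theta\Sigma)^{1/p}/k$, and
\[
\Big\|\sup_{\la\in\La}\sum_{\p}X_\p(\la)\Big\|_p\leq\sum_k\|Y_k\|_p\lesssim(\Theta\Sigma)^{1/p}\log P.
\]
Up to an error $O(\eta i)$, the exponent of $P$ in our bound for $\Theta\Sigma$ is
\[
-(p-1-b)\big(j(n-1)-1\big)-(i-j)/2\quad\text{if }j\geq1,\qquad p-1-i/2\quad\text{if }j=0.
\]
Both are at most $-i\min\{p-1-b,\,3/2-p\}$. Taking $\eta$ small and summing over $i\geq1$ and $0\leq j\leq i$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{prof}]
Let $\mathcal N(\cP)$ be the best constant for $\cP$. Positivity and Fubini's theorem give $\mathcal N(\cP\cup\cP')\leq \mathcal N(\cP)\mathcal N(\cP')$ for disjoint $\cP$ and $\cP'$.

Let $\cQ$ be a set of primes in $[P,P^{1+\eta})$ and $f$ a function of $x_\cQ$. Convolution with $\nu_{\la,\p}$ is integration in $x_\p$ plus $\sum_{i\geq1}T_{\p^i,\la}$, acting in that variable. Order $\cQ$, replace these convolutions by integrations one at a time, and average the resulting telescoping sum over all orderings. Given the set $\cS$ of the first $s$ primes, each of them is in position $s$ with probability $1/s$. Hence
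\[
\nu_\la^\cQ*f=\int f+\sum_{s=1}^{|\cQ|}\frac1s\avg_{\cS\subset\cQ,\ |\cS|=s}\nu_\la^{\cQ\setminus\cS}*L_\la^\cS f,
\]
where $L^\cS_\la$ acts in $x_\cS$ only. Since $\nu_\la^{\cQ\setminus\cS}$ is positive, we may replace $L_\la^\cS f$ by its maximal function. Lemma \ref{first} then yields
\[
\mathcal N(\cQ)\leq1+CP^{-\delta}\log P\ \max_{\cQ'\subsetneq\cQ}\mathcal N(\cQ').
\]
By induction on $|\cQ|$, the constant $\mathcal N(\cQ)$ is always finite and is $1+O(P^{-\delta}\log P)$ for large $P$. The product of these bounds over $P=2^{(1+\eta)^m}$, $m\geq0$, converges.
\end{proof}

\section{$\ell^p$-estimates}

A cube $B\subset\Z^n$ is equidistributed only to moduli smaller than its side, whereas Lemma \ref{prof} involves all primes up to $M$ jointly. We need one lemma to pass from $B$ to $G$ and another to return. Both rest on the following version of the density-restoring partition of \cite{GPW} (compare the spread approximations of \cite{KZ}).

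\begin{lemma}\label{part}
Let $0<\eps,\theta<1$. Let $\cD\subset\N$ have least element $d_0$, and suppose that for all $d\in\cD$ and $q\leq M$ some $d'\in\cD$ with $d'\leq M^2d$ is divisible by both $d$ and $q$. Put $D=d_0(2/\theta)^{1/\eps}$ and let $B$ be a cube of side at least $2nM^2D$. Then any $E\subset B$ can be partitioned into a remainder of size at most $\theta|B|$ and nonempty sets $E_s$ with the following property. Each $E_s$ lies in a residue class $\cC_s\subset G$ to a modulus $d_s\in\cD$ with $d_s\leq D$, and
\[
\avg_{E_s}h\leq M^{2\eps}\avg_{\cC_s}h\qquad\text{whenever $h\geq0$ is $q$-periodic and $q\leq M$}.
\]
\end{lemma}

\begin{proof}
The size of $B$ ensures that
\begin{equation}\label{cell}
|B\cap\cC|\leq2d^{-n}|B|\quad\text{for every class $\cC$ to a modulus }d\leq M^2D.
\end{equation}
If $|E|>\theta|B|$, choose a class $\cC$ to a modulus $d\in\cD$, $d\leq M^2D$, that maximizes $d^{n-\eps}|E\cap\cC|$. The maximum is at least $d_0^{-\eps}\theta|B|$ and at most $2d^{-\eps}|B|$, so $d\leq D$. Given $q$, take $d'$ as in the hypothesis. By maximality each class modulo $d'$ inside $\cC$ contains at most $M^{2\eps}(d/d')^n|E\cap\cC|$ points of $E$. So $E\cap\cC$ has the stated property. Remove it and repeat.
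\end{proof}

\begin{lemma}\label{in}
Let $1+\beta(\La)<p<3/2$ and $\eps>0$. There is $C$ such that if $B$ is a cube of side at least $M^C$, $F\subset B$, and $\phi$ is the measure on $G$ giving mass $1/|B|$ to each point of $F$, then
\[
\int_G\sup_{\la\in\La}\Big(\sum_{q\leq M}|\Delta_q\nu_\la*\phi|\Big)^p\lesssim M^\eps\frac{|F|}{|B|}.
\]
\end{lemma}

\begin{proof}
Put $\rho=|F|/|B|$ and apply Lemma \ref{part} with $\cD=\N$ and $\theta=M^{-(n+1)p'}$. At most $M^{n+1}$ frequencies occur, so the remainder contributes $O(M^{n+1}\min\{\theta,\rho\})=O(\rho^{1/p})$ pointwise to the sum over $q$. Let $\phi_s$ be the restrictions of $\phi$ to the other pieces. Then
\begin{equation}\label{spr}
\E_q\phi_s\leq M^{2\eps}\E_q\E_{d_s}\phi_s=M^{2\eps}\E_{(q,d_s)}\phi_s\qquad(q\leq M).
\end{equation}
As $d_s\leq M^{O(1)}$, we have $\tau(d_s)\lesssim M^\eps$. Likewise, the number of $c\leq M$ composed of primes dividing $d_s$ is at most $M^{\eps/2}\prod_{\p|d_s}(1-\p^{-\eps/2})^{-1}\lesssim M^\eps$.

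Write $q=cd$ with $c$ of this kind and $(d,d_s)=1$. Then
\[
\Delta_q\phi_s=\sum_{b|c}\mu(c/b)\phi_{s,b,d},\qquad\text{where }\ \phi_{s,b,d}=\sum_{d'|d}\mu(d/d')\E_{bd'}\phi_s.
\]
Let $\cP$ be a uniformly random set of primes up to $M$, and let $\cP^c$ be its complement in the set of all primes. Say that $\cP$ separates $(b,d)$ if it contains every prime factor of $b$ and none of $d$. This has probability $2^{-\omega(bd)}\gtrsim M^{-\eps}$. It follows that for every $\la$,
\[
\sum_s\sum_{q\leq M}|\Delta_q\nu_\la*\phi_s|\lesssim M^{2\eps}\avg_\cP\nu_\la^\cP*H_\cP,\qquad
H_\cP=\sum_s\sum_{(b,d)}\sup_{\la'\in\N}|\nu_{\la'}^{\cP^c}*\phi_{s,b,d}|.
\]
The inner sum is over the separated pairs with $bd\leq M$, $(d,d_s)=1$, and $b$ composed of primes dividing $d_s$. By Lemma \ref{prof} it suffices to prove $\|H_\cP\|_p^p\lesssim M^{O(\eps)}\rho$.

Fix $x_\cP$. As a function of $x_{\cP^c}$, $\phi_{s,b,d}$ is the projection of $\E_{bd}\phi_s$ onto the frequencies with denominator $d$. By \eqref{spr} its $L^2$ norm is at most $M^{2\eps}\E_{(b,d_s)}\phi_s(x_\cP)$. Only the $T_{q,\la'}$ with $d|q$ act on it, so by \eqref{gauss} the maximal operator in $H_\cP$ multiplies this norm by $O(d^{1-n/2})$. That factor is summable in $d$. Taking $L^p$ norms in $x_\cP$ and using $p\leq2$, we obtain
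\[
\|H_\cP\|_p\lesssim M^{3\eps}\|\Psi\|_p,\qquad\Psi=\sum_s\sum_{b|d_s}\E_b\phi_s.
\]
Clearly $\int\Psi\lesssim M^\eps\rho$. For $b|d_s$, \eqref{cell} gives
\[
\E_b\Psi=\sum_{s'}\sum_{b'|d_{s'}}\E_{(b,b')}\phi_{s'}\lesssim M^\eps\sum_{c|b}\E_c\phi\lesssim M^{2\eps}.
\]
Therefore $\int\Psi^2=\sum_s\sum_{b|d_s}\int\E_b\phi_s\cdot\E_b\Psi\lesssim M^{3\eps}\rho$, and the lemma follows from $\Psi^p\leq\Psi+\Psi^2$.
\end{proof}

To return to $\Z^n$ we use the following theorem of Frankston, Kahn, Narayanan, and Park \cite{FKNP}, which builds on \cite{ALWZ}. There is an absolute constant $K$ with this property. Let $S$ be a random subset of a finite set with $|S|\leq m$, where $m\geq2$, and suppose that $\Pr(T\subset S)\leq Z^{-|T|}$ for every set $T$. Let $W$ contain each element independently with probability $K(\log m)/Z\leq1$. Then with probability at least $1/2$, $W$ contains some possible value of $S$.

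Placing $S$ in a randomly chosen one of $h$ disjoint copies of the ground set gives the variant we need:
\begin{equation}\label{fknp}
\Pr(T\subset S)\leq hZ^{-|T|}\text{ for all }T\quad\Longrightarrow\quad\Pr(W\text{ contains a value of }S)\geq\frac1{2h}.
\end{equation}
The use made of it here is in the spirit of the work of Park and Pham on selector processes \cite{PP}.

\begin{lemma}\label{out}
Let $1\leq p\leq2$ and $\eps>0$. There is $C$ with the following property. Let $X_{q,\la}\geq0$ be $q$-periodic functions on $\Z^n$, where $q\leq M$ and $\la$ ranges over a countable set of size $J\leq\infty$, and put $X^*=\sup_\la\sum_{q\leq M}X_{q,\la}$. If $B$ is a cube of side at least $\min\{(JM)^C,M!\}$, then for all $\alpha>0$,
\[
\alpha^p|\{x\in B:X^*(x)>\alpha\}|\lesssim M^\eps|B|\int_G(X^*)^p.
\]
\end{lemma}

\begin{proof}
Since $X^*$ has period $M!$, we may assume that the side is less than $M!$, and so that $J$ is finite. Let $E$ be the set on the left and $\rho=|E|/|B|$. Since $\sup X^*\leq M^n\int X^*$, we may also assume that $M$ is large and $\rho\geq M^{-2n}$. Put $\theta=(2JM^{2n})^{-1}$ and define $z\geq2$ by $M^z=(2/\theta)^{1/\eps}$. Choose $C$ so that $(JM)^C\geq2nM^{2z+2}$. Then $z<M$.

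\emph{Coordinates.} Let $d_0=\prod_{\p\leq z}\p^{\lfloor\log M/\log\p\rfloor}\leq M^z$. Let $\cD$ consist of the products of $d_0$ with numbers $\p^{2^i}$, $i\geq0$, for distinct primes $z<\p\leq M$. Each $q\leq M$ divides some $d_0q'\in\cD$ with $q'\leq q^2$; take the least one. Thus Lemma \ref{part} applies, with $D\leq M^{2z}$.

By the \emph{coordinates} of $x\in G$ we mean its residue modulo $d_0$ and, for $z<\p\leq M$ and $i\geq0$, the block of its $\p$-adic digits in the positions $j$ with $2^{i-1}<j\leq2^i$. The units digit has position $1$. The coordinates are independent and uniformly distributed. A class modulo $d\in\cD$ is obtained by prescribing a set $V(d)$ of them, and for $d\leq D$ we have $|V(d)|\leq m:=1+2z\log_2M$. Put $L=K\log m$.

A $q$-periodic function depends only on the coordinates in $V_q=V(d_0q')$. A prime $\p>z$ with $\p^i\|q$ accounts for $1+\lceil\log_2i\rceil\leq\min\{i,2\log_2(i+1)\}$ of them. By the divisor bound and $z<M$,
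\begin{equation}\label{Vq}
|V_q|\leq1+\min\Big\{\frac{\log M}{\log z},\ 2\log_2\tau(q)\Big\}\lesssim\frac{\log M}{\log z+\log\log M}\lesssim\frac{\log M}L.
\end{equation}

\emph{A spread family.} Split $E$ into $J$ sets, on each of which $\sum_qX_{q,\la}>\alpha$ for one fixed $\la$, and apply Lemma \ref{part} to each. We obtain disjoint sets $E_s\subset\cC_s$ covering at least half of $E$, and indices $\la_s$, such that
\begin{equation}\label{wit}
\sum_{q\leq M}\avg_{\cC_s}X_{q,\la_s}\geq M^{-2\eps}\alpha.
\end{equation}
Let $V$ be the finite set of coordinates that occur in some $V(d_s)$ or $V_q$. Let $Z\geq L$ be a common multiple of the sizes of their ranges. For each $v\in V$ fix a map from $[Z]=\{1,\dots,Z\}$ onto the range of $v$ with fibres of equal size.

Choose $x$ uniformly from $\bigcup E_s$, say $x\in E_s$. For each $v\in V(d_s)$ choose $t_v$ uniformly and independently from the fibre over the $v$th coordinate of $x$. Let
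\[
S=\{(v,t_v):v\in V(d_s)\}\subset V\times[Z].
\]
If $T\subset S$ has positive probability, then $T$ prescribes distinct coordinates of $x$, all lying in some $V(d_s)$. The points with these coordinates form a union of classes modulo $d_s$, so by \eqref{cell} their density in $B$ is at most twice their Haar measure. Hence $\Pr(T\subset S)\leq(4/\rho)Z^{-|T|}$. Let $W\subset V\times[Z]$ contain each element independently with probability $L/Z$. By \eqref{fknp} with $h=\lceil4/\rho\rceil$, it contains a value of $S$ with probability at least $\rho/10$.

Let $W_v\subset[Z]$ be the slice of $W$ at $v$, and put
\[
\Pi=\max_{q\leq M}\prod_{v\in V_q}(2+2|W_v|).
\]
The $|W_v|$ are independent and binomial with mean $L$. By \eqref{Vq}, each fixed moment satisfies
\[
\E\,\Pi^k\leq M(C_kL)^{O(k\log M/L)}=M^{1+o(1)},
\]
because $L\gtrsim\log\log M$. Taking $k$ large shows that $\Pr(\Pi>M^\eps)\leq\rho/20$. So with probability at least $\rho/20$, the set $W$ contains a value of $S$ and $\Pi\leq M^\eps$.

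\emph{Resampling.} Given $W$, choose a point of $[Z]$ for each $v\in V$ independently, as follows. With probability $1/2$ choose it uniformly from $W_v$, if that set is nonempty, and otherwise choose it uniformly from $[Z]$. By symmetry these points are unconditionally independent and uniform. Their images are therefore the coordinates in $V$ of a Haar-distributed point $y\in G$.

Suppose that $W$ contains a value of $S$ arising from $E_s$, and condition on $W$. Each coordinate $v\in V(d_s)$ of $y$ takes the value prescribed by $\cC_s$ with probability at least $1/(2|W_v|)$. The law of every other coordinate is at least half the uniform law. Thus
\[
\E[X_{q,\la_s}(y)\mid W]\geq\Pi^{-1}\avg_{\cC_s}X_{q,\la_s}.
\]
By \eqref{wit}, $\E[X^*(y)\mid W]\geq M^{-3\eps}\alpha$ with probability at least $\rho/20$. Jensen's inequality now gives $\int(X^*)^p\gtrsim\rho M^{-3\eps p}\alpha^p$.
\end{proof}

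\begin{proof}[Proof of Lemma \ref{lp}]
Cover $\La\cap[M^{C_0},\infty)$ by the blocks $\La\cap[Q,Q^2)$ with $Q=M^{2^jC_0}$, $j\geq0$. Stop as soon as $Q^{1/4}\geq M!$, and take $\La\cap[Q,\infty)$ as the last block. There are $O(\log M)$ blocks, so it suffices to treat one of them, say $\La'$. Tile $\Z^n$ by cubes $B$ of side $\lceil Q^{1/4}\rceil$ with centres $x_B$. Since $\La$ is sparse, these cubes are large enough for Lemma \ref{in}, and for Lemma \ref{out} with $J=|\La'|$, once $C_0$ is large.

Let $t=\la^{1/2}/M$, and let $k_\la^+$ be the average of $t^{-n}(1+|x|/t)^{-n-1}$ over translations by the points of the sphere of radius $\la^{1/2}$. Then $|k_\la|+t|\nabla k_\la|\lesssim k_\la^+$, and $k_\la^+$ is essentially constant at scale $t$. Moreover $t\geq M^{n+1}Q^{1/4}$ for large $C_0$. So for $x\in B'$ and $y\in B$,
\[
k_\la(x-y)=k_\la(x_{B'}-x_B)+O\big(M^{-n-1}k_\la^+(x_{B'}-x_B)\big).
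\]
Let $\phi_B$ be the measure of Lemma \ref{in} for the set $F\cap B$. Since $|\sum_{q\leq M}\Delta_q\nu_\la|\lesssim M^{n+1}$, we have for $x\in B'$ that
\[
|\Omega_{\la,M}*\one_F(x)|\lesssim\sum_{q\leq M}\sum_B|B|\,k_\la^+(x_{B'}-x_B)\,|\Delta_q\nu_\la*\phi_B(x)|.
\]
Here the error has been absorbed by the term $q=1$, as $\Delta_1\nu_\la*\phi_B\asymp|F\cap B|/|B|$. The sum over $B$ is a nonnegative $q$-periodic function of $x$, so Lemma \ref{out} applies on each $B'$. With $Y_B=\sup_{\la\in\La}\sum_{q\leq M}|\Delta_q\nu_\la*\phi_B|$, it gives
\[
\alpha^p\Big|\Big\{\sup_{\la\in\La'}|\Omega_{\la,M}*\one_F|>\alpha\Big\}\Big|\lesssim M^\eps\int_G\sum_{B'}|B'|\sup_{\la\in\La'}\Big(\sum_B|B|\,k_\la^+(x_{B'}-x_B)Y_B(x)\Big)^pdx.
\]
For fixed $x$, regard $(Y_B(x))_B$ as a step function $Y$ on $\R^n$. The integrand is comparable to $\|\sup_{\la\in\La'}k_\la^+*Y\|_{L^p(\R^n)}^p$. Now $k_\la^+*Y$ is dominated by the Euclidean spherical average, of radius $\la^{1/2}$, of the Hardy--Littlewood maximal function of $Y$. Since $p>1+\kappa(\La)/(n-1)$, the theorem of \cite{SWW} bounds the integrand by $O(\sum_B|B|Y_B(x)^p)$. By Lemma \ref{in}, the integral of this over $G$ is $O(M^\eps|F|)$.
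\end{proof}

\section{$\ell^2$-estimates}

This part uses only the approximation formula of \cite{MSW} and its standard companions.

\begin{proof}[Proof of Lemma \ref{l2}]
By \cite[Section 3 and Proposition 4.1]{MSW}, $\bar A_\la$ is the sum of the operator with multiplier
\begin{equation}\label{msw}
\sum_{q\geq1}\sum_{a\in U_q}e(-\la a/q)\sum_{\bfa\in\Z^n}F_q(a,\bfa)\,\zeta(q\xi-\bfa)\,\ds\big(\la^{1/2}(\xi-\bfa/q)\big)
\end{equation}
and an error whose maximal operator over $Q\leq\la\leq2Q$ has $\ell^2$ norm $O(Q^{1-n/4})$. The error is acceptable after summing over dyadic $Q\geq M^{10}$.

We use the following consequence of \cite[Corollary 2.1]{MSW} and Plancherel's theorem. Suppose that multipliers $m_\la$ have a maximal operator of norm at most $H$ on $L^2(\R^n)$, and that $g$ is $q$-periodic. Then the multipliers
\[
\sum_{\bfa\in\Z^n}g(\bfa)\zeta(q\xi-\bfa)m_\la(\xi-\bfa/q)
\]
have a maximal operator of norm $O(H\max|g|)$ on $\ell^2$. One may take $H=O(1)$ for $\ds(\la^{1/2}\xi)$ and for $\widetilde k_\la(\xi)$, and $H=O(M^{1-n/2})$ for their difference; see \cite{Rubio}.

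The terms $q>M$ of \eqref{msw} therefore contribute $O(\sum_{q>M}q^{1-n/2})=O(M^{-1/2})$. In the other terms we replace $\ds(\la^{1/2}\,\cdot)$ by $\widetilde k_\la$, at a cost of $O(M^{1-n/2})$. As $\la\geq M^{10}$, we have $\zeta(q\xi)=1$ on the support of $\widetilde k_\la$ for $q\leq M$. What remains is
\[
\sum_{q\leq M}\sum_{a\in U_q}e(-\la a/q)\sum_{\bfa\in\Z^n}F_q(a,\bfa)\,\widetilde k_\la(\xi-\bfa/q).
\]
By Poisson summation and \eqref{mult}, the multiplier of $\Omega_{\la,M}$ is the same expression, except that it also contains the terms with $q>M$ for which $\bfa/q$ has reduced denominator $d\leq M$. For fixed $q$, $a$ and $d|q$, these terms have the form above with period $d$ and $\max|g|\lesssim q^{-n/2}$. Their total contribution is
\[
O\Big(\sum_{q>M}\tau(q)q^{1-n/2}\Big)=O(M^{-1/3}).\qedhere
\]
\end{proof}

At a rational point with denominator at most $M$, the multiplier of $\Omega_{\la,M}$ equals the Fourier coefficient of $\nu_\la$. Taking $M=\lfloor\la^{1/10}\rfloor$ in Lemma \ref{l2}, we see that for any class $\cC$ to a modulus at most $\la^{1/10}$,
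\begin{equation}\label{equi}
\frac{\#\{x\in\cC\cap\Z^n:|x|^2=\la\}}{r(\la)}=\frac{\nu_\la(\cC)}{\nu_\la(G)}+O(\la^{-1/30}).
\end{equation}
Suppose that $\cC$ is a primitive solution of $|x|^2\equiv\la$ modulo an odd prime power $d=\p^i$, that is, a solution not divisible by $\p$. By Hensel's lemma the main term is then $d^{1-n}/\nu_{\la,\p}(G_\p)$. There are at least $d^{n-1}/2$ such solutions, since there are at least $\p^{n-1}(1-\p^{1-n/2})-1$ of them modulo $\p$.

\section{Lower bounds}

If $A_*$ is bounded on $\ell^p$, then truncation to large cubes shows that $\|A_*f\|_{L^p(G)}\lesssim\|f\|_{L^p(G)}$ for periodic $f$. The next lemma uses the familiar test functions; compare \cite{CH,Hughes2,SWW}.

\begin{lemma}\label{easy}
Let $\La$ be arbitrary and let $A_*$ be bounded on $\ell^p$. Then $N(q)\lesssim q^{(n-1)(p-1)}$ and $N_\infty(t)\lesssim t^{(n-1)(p-1)}$ for $t\geq1$.
\end{lemma}

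\begin{proof}
Let $f$ be the indicator of $q\Z^n$. Then $A_\la f$ has integral $q^{-n}$ over $G$ and is supported where $|x|^2\equiv\la\bmod q$. By \eqref{count} and H\"older's inequality, $\|A_\la f\|_p^p\gtrsim q^{-np+p-1}$. Distinct residues give disjoint supports, and the first claim follows.

Now take $m$ radii in $[R,2R]$ that are $R/t$-separated. If $t\leq R$, let $f$ be the indicator of the ball of radius $R/(3t)$. The functions $A_\la f$ are supported in disjoint annuli with $O(R^n/t)$ lattice points each, and the same argument gives $m\lesssim t^{(n-1)(p-1)}$. If $t>R$, a point mass gives $m\lesssim R^{(n-2)(p-1)}$, which is stronger.
\end{proof}

The gain from using many primes together is captured by the following.

\begin{lemma}\label{many}
Let $\La$ be sparse and let $A_*$ be bounded on $\ell^p$, where $1<p\leq2$. If $d_1,\dots,d_k\in[D,2D)$ are powers of distinct odd primes, then
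\[
N(d_1\cdots d_k)^{1/k}\lesssim D^\eps(D^{n-1}/k)^{p-1}.
\]
\end{lemma}

\begin{proof}
We may assume that $D$ is large, and we note that $k\leq D$. Discard the $O(D^\eps)$ elements of $\La$ below $D^{30n}$. Let $\Gamma\subset\prod_i\Z/d_i\Z$ be the image of the rest, and write $|\Gamma|=H^k$. It suffices to bound $H$, and we may assume $H\geq4$. Put $v=\lfloor H/4\rfloor$ and $\theta=2D^{1-n}/v$.

Let $Y_i\subset(\Z/d_i\Z)^n$ contain each point independently with probability $\theta$, and let $f=\sum_i\one_{Y_i}$. As $f$ is integer-valued and $k\theta\leq1$,
\[
\E f(x)^p\leq\E f(x)^2\leq2k\theta.
\]
Fix $x$. Call a residue $t\bmod d_i$ \emph{marked} if $x-u\in Y_i$ for some primitive solution $u$ of $|u|^2\equiv t\bmod d_i$. Marks for different $i$ are independent. Any $v$ residues modulo $d_i$ include a marked one with probability at least $1-(1-\theta)^{vD^{n-1}/2}\geq1/2$. Let $\Phi(\Gamma)$ be the expectation of the largest number of marked entries in an element of $\Gamma$. By \eqref{equi}, $\E A_*f(x)\gtrsim D^{1-n}\Phi(\Gamma)$.

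We claim that every nonempty $\Gamma$ satisfies
\[
\Phi(\Gamma)\geq\frac{\log|\Gamma|-k\log(2v)}{2\log(4D)}.
\]
This is trivial for $k=0$. For the inductive step, consider the fibres of $\Gamma$ over the first entry. If one of them has size at least $|\Gamma|/(2v)$, apply the inductive hypothesis to it. Otherwise at least $v$ fibres have size at least $|\Gamma|/(4D)$, since such fibres contain more than half of $\Gamma$. Pass to one of these, choosing one over a marked residue if possible. This gains at least $1/2$ in expectation and lowers $\log|\Gamma|$ by at most $\log(4D)$, which proves the claim.

In our case $\Phi(\Gamma)\gtrsim k/\log D$. By Jensen's inequality and the boundedness of $A_*$,
\[
(kD^{1-n}/\log D)^p\lesssim k\theta\lesssim kD^{1-n}/H,
\]
which is the required bound on $H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Boundedness was proved in Section 2. For the converse, by interpolation with $\ell^\infty$ it suffices to show that boundedness on $\ell^p$, with $1<p\leq2$, implies $p\geq p(\La)$. Lemma \ref{easy} gives $\kappa(\La)\leq(n-1)(p-1)$.

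Write $q=q_0q_1q_2\cdots$, where $q_0$ is a power of two and, for $j\geq1$, $q_j$ is the product of the $k_j$ odd prime powers in $[2^j,2^{j+1})$ that exactly divide $q$. We have $N(q)\leq\prod_jN(q_j)$ and $C^{\omega(q)}\lesssim q^\eps$. So Lemmas \ref{easy} and \ref{many} give
\[
N(q)\lesssim q^{2\eps}\Big(q^{n-1}\Big/\prod_jk_j!\Big)^{p-1}.
\]
Let $k=\sum_jk_j\geq\omega(q)-1$. By the multinomial theorem,
\[
\frac{k!}{\prod_jk_j!}\leq\Big(\sum_{j\geq1}2^{-\eps j}\Big)^k\prod_j2^{\eps jk_j}\lesssim q^{2\eps}.
\]
Hence $N(q)\lesssim q^{O(\eps)}(q^{n-1}/\omega(q)!)^{p-1}$ for every $\eps>0$, and so $\beta(\La)\leq p-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Boundedness follows from Theorem \ref{thm1}. By interpolation it remains to treat $\la_l=l!+l$ at $p=(n-1)/(n-2)$. This sequence is lacunary and visits every residue class infinitely often. Let
\[
f(x)=\prod_{2<\p\leq P}\big(1+\p^{n-2}\one_{\p|x}\big),\qquad\text{so that}\quad\int_Gf^p=\prod_{2<\p\leq P}\big(1+\p^{-1}+O(\p^{-2})\big)\asymp\log P.
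\]
Given $x$, let $\la\to\infty$ in $\La$ with $\la\equiv|x|^2$ modulo all of these primes. By \eqref{equi} and the remark after it,
\[
A_*f(x)\geq\prod_{2<\p\leq P,\ \p\nmid x}\Big(1+\frac1{\p(1+C\p^{-3/2})}\Big).
\]
Thus $\int_G(A_*f)^p\gtrsim(\log P)^p$, and we let $P\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Necessity is Lemma \ref{easy}. Conversely, $|\La\cap[1,q]|\leq N(q)$, so the two conditions imply that $\La$ is sparse and $p(\La)=1$. Theorem \ref{thm1} then applies.
\end{proof}

\section{Further remarks}

The sequence $\la_l=l!$ is suggested at the end of \cite{Cook} as another candidate for the full range $p>1$. It does not have this property. Every nonzero residue modulo $\p$ is a quotient of two factorials, so $N(\p)^2\geq\p-1$. By Lemma \ref{easy}, $A_*$ is unbounded for $p<1+1/(2n-2)$.

The dyadic radii, $\la_l=4^l$, appear to be as bad as a lacunary sequence can be. Assume that for each $\eps>0$ and all large $P$ there are at least $P^{1-\eps}$ primes $\p\leq P$ for which $\p-1$ has a prime factor exceeding $P^{1-\eps}$. This would follow from the Poisson--Dirichlet law announced in the preprint \cite{PD}. For all but $O(P^{2\eps})$ of these primes the large factor divides the order of $4$ modulo $\p$, and each large factor arises from at most $P^\eps$ primes. We can therefore select $k\geq P^{1-3\eps}$ of them whose orders contain distinct large factors. Their product $q$ has $N(q)\geq P^{(1-\eps)k}$ and $q^{n-1}/k!\leq(3P^{n-2+3\eps})^k$. Under the stated assumption, then, $p(\La)=(n-1)/(n-2)$.

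Two questions are left open. Theorem \ref{thm1} does not decide what happens at $p=p(\La)$ for a general sparse set, and it does not cover sets of polynomial density. If $\gamma=\limsup_{Q\to\infty}\log|\La\cap[1,Q]|/\log Q$, then a point mass forces $p\geq1+2\gamma/(n-2)$, as in \cite{Hughes2}. It is natural to amend Hughes's conjecture to say that the critical exponent of an arbitrary $\La$ is
\[
\max\Big\{p(\La),\ 1+\frac{2\gamma}{n-2}\Big\}.
\]
We have proved this only for $\gamma=0$. Our upper bound uses sparsity to discard the small radii and to meet the size condition in Lemma \ref{out}. Removing it seems to require new information on the minor arcs.

\end{document}
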